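\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}

\title{Maximum Matching in General Graphs in $O(n^2)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On dense graphs, the Micali--Vazirani bound for maximum cardinality matching is $O(n^{2.5})$. Two recent randomized algorithms reduce it to $n^{2+o(1)}$.

We give a Las Vegas algorithm that finds a maximum matching in any graph on $n$ vertices in expected time $O(n^2)$. This is linear time on dense graphs, and it is optimal when the input is an adjacency matrix. To our knowledge the bound is new even for bipartite graphs.
\end{abstract}

\section{Introduction}

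The Micali--Vazirani (MV) algorithm \cite{MV}, proved correct by Vazirani \cite{Vaz}, finds a maximum matching in a graph with $n$ vertices and $m$ edges in time $O(m\sqrt n)$. In 2026 this was improved to $(n+m)^{1+o(1)}$ by OpenAI \cite{OAI} and, on dense graphs, to $n^{2+o(1)}$ by Li, Li and Zhang \cite{LLZ}. Both algorithms are randomized. We determine the randomized complexity of the dense case up to a constant factor: \emph{a maximum matching can be found in expected time $O(n^2)$ on a word RAM} (Theorem~\ref{thm.main}).

Our algorithm is built around Edmonds' search \cite{Edm}, which repeatedly needs an edge that extends its current forest. We must supply such edges to almost $n$ successive searches, while spending only constant time, on average, per entry of the adjacency matrix.

To do so we give each edge a level, and look at edges of level $j$ at rate $2^{-j}$. Edges that point the wrong way across the forest occasionally move to higher levels. A counting argument shows that the edges of a fixed maximum matching are, on balance, found faster than they move up. Levels are never written on the edges, since that alone would take too long. They are defined by nested partitions of a set of size $2n$.

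\subsection{Contributions of this Paper}

Two tools make the bound possible.

\begin{enumerate}
\item \emph{Implicit levels.} The nested partitions reduce the work on the matrix to $o(n^2)$ individual accesses, $O(n\log n)$ word-parallel scans of a row or column, and polylogarithmically many requests for all the edges in a submatrix. Blossoms are handled by a coloring of the forest, analyzed in Section~\ref{sec.structure}.
\item \emph{Submatrix requests in linear total time.} Any polylogarithmic number of adaptively chosen submatrices can be emptied in total time $O(n^2)$ (Section~\ref{sec.fresh}).
\end{enumerate}

The closest earlier work is \cite{LLZ}. From it we take the plan of feeding a search with randomly probed edges, the analysis by a potential summed over an unknown optimal solution, and the separate treatment of large and small blossoms. That algorithm changes weights one edge at a time and samples by expander techniques. Our nested partitions, with their charging to the smaller side, resemble those used for dynamic connectivity \cite{HLT}.

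The second tool refines an idea of Larsen and Williams \cite{LW}. They remember which submatrices have been emptied, and locate the entries not yet seen by the polynomial method of \cite{AWY}. Our addition is to locate them in constant amortized time each. For this we sketch a sparse matrix product, in the spirit of \cite{Pagh}. Our first matching is obtained by sampling in the manner of Clarkson \cite{Cla} and Assadi \cite{Ass}, and we use the logarithmic method of Bentley and Saxe \cite{BS} for insertions.

\subsection{Running Time and Related Papers}

Before 2026 the best bounds for dense general graphs were $O(n^{2.5}/\log n)$ \cite{GK} and, with randomization, $O(n^\omega)$ \cite{MS}, where $\omega$ is the exponent of matrix multiplication. For bipartite graphs, the bounds $(m+n^{1.5})\log^{O(1)}n$ \cite{BLN} and $m^{1+o(1)}$ \cite{CKL} were known.

Our bound improves on MV whenever $m/n^{1.5}\to\infty$. It improves on \cite{LLZ}, and on \cite{OAI} for dense graphs, by removing the factor $n^{o(1)}$. For $m\le n^{2-\epsilon}$ the bound of \cite{OAI} remains better. Our result is asymptotic, and we make no claim of practicality.

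The bound is tight for matrix input. Take the complete bipartite graph with sides of sizes $\lfloor n/3\rfloor$ and $\lceil 2n/3\rceil$. Any additional edge inside the larger side increases the size of a maximum matching. So an algorithm that is always correct must inspect all $\Omega(n^2)$ pairs on that side.

We use a RAM with words of $\Theta(\log n)$ bits, the usual arithmetic and Boolean operations, and random words. The graph $G=(V,E)$ is simple, and $n$ exceeds a suitable constant. Throughout, $L$ is the power of two with $\log_2 n\le L<2\log_2 n$.

\section{Listing Fresh Pairs}
\label{sec.fresh}

This section does not involve matchings. Fix a positive integer $c$ and let $Q=L^c$. We receive at most $Q$ \emph{rectangles} $S_i\times T_i\subseteq V\times V$, one at a time. Each may depend on our earlier answers. A pair in $S_i\times T_i$ is \emph{fresh} if it lies in no earlier rectangle. For each rectangle we must list a subset of it that includes all its fresh pairs.

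We use Coppersmith's algorithm \cite{Cop}; see \cite{Wil} for an exposition and its use over $\mathbb F_2$.

\begin{fact}\label{fact.cop}
The product of an $N\times\lfloor N^{0.1}\rfloor$ matrix and a $\lfloor N^{0.1}\rfloor\times N$ matrix over $\mathbb F_2$ is computed by a straight-line program with $N^2\log^{O(1)}N$ additions and multiplications. The program can be constructed in time $N^{O(1)}$.
\end{fact}

Let $D=Q^{\log_2Q}=2^{O((\log\log n)^2)}$, and write $|U|$ for the number of ones in a matrix $U$.

\begin{lemma}\label{lem.product}
Let $X$ and $Y$ be given $n\times D$ and $D\times n$ matrices over $\mathbb F_2$, and let $U=XY$. In expected time $O(|U|+n^2/Q)$ we can list a set of positions which, with probability at least $1-n^{-3}$, includes every one of $U$.
\end{lemma}

\begin{proof}
Let $b=\lfloor \log_2 n/(2\log_2(QL))\rfloor=\Theta(\log n/\log\log n)$. We run a round for each $p=1/Q,2/Q,4/Q,\ldots,1/2$, on the rows not yet finished.

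\textbf{A round.} Put $z=\lfloor b/(6p)\rfloor$. Permute the columns at random and cut them into $\Theta(pn/b)$ segments of length $z$, the last possibly shorter. Choose independent random strings $r_1,\ldots,r_z$ of $6L$ bits. The \emph{signature} of a subset of $\{1,\ldots,z\}$ is the exclusive-or of the corresponding strings. There are at most $(z+1)^b\le(QL)^b\le\sqrt n$ subsets of size at most $b$. Store them by signature in a trie of constant depth, built in time $O(n)$.

For each unfinished row and each segment, compute the signature of the set of positions at which $U$ has a one, and look it up. If at most a fraction $p$ of the lookups of a row fail, the row is finished. In that case we list the positions returned by its successful lookups and all positions of its other segments, $O(pn)$ positions in all. Rows unfinished after the last round are listed in full.

A lookup returns a wrong set with probability at most $\sqrt n\,2^{-6L}$. There are at most $n^2\log_2Q$ lookups, so the error bound follows.

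\textbf{Computing the signatures.} For a segment $\sigma$ with columns $\sigma_1,\sigma_2,\ldots$, let $Y'(g,\sigma)=\bigoplus_iY(g,\sigma_i)\,r_i$. Computing $Y'$ takes time $O(nD)$. The signature for row $u$ and segment $\sigma$ is $\bigoplus_gX(u,g)\,Y'(g,\sigma)$. Thus each of the $6L$ bit positions calls for a matrix product over $\mathbb F_2$, and all these products have the same shape.

Cut the output into $N\times N$ tiles, where $N=D^{10}=n^{o(1)}$. On each tile run the program of Fact~\ref{fact.cop} for all bit positions at once, using bitwise operations on $O(1)$ words. Since $\log^{O(1)}N=(\log\log n)^{O(1)}\le b$, a round takes time $O(pn)$ per unfinished row, plus $n^{1+o(1)}$.

\textbf{The total time.} Consider a row with $\rho n$ ones. It costs $O(n)$ in any case, so assume $\rho\le1/2$. The rounds up to and including the first with $p\ge\rho$ cost $O(\rho n+n/Q)$. In that round a segment has more than $b$ ones with probability at most
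\[
\binom zb\rho^b\le(ez\rho/b)^b\le2^{-b}.
\]
Only such a segment can cause a lookup to fail. By Markov's inequality the row survives the round with probability at most $Q2^{-b}\le1/Q$. Its expected cost is therefore $O(\rho n+n/Q)$. Summing over the rows proves the lemma.
\end{proof}

\begin{theorem}\label{thm.fresh}
All the rectangles can be answered in total expected time $O(n^2)$. With probability at least $1-1/n$ no fresh pair is missed.
\end{theorem}

\begin{proof}
On receiving the $i$th rectangle, choose $t=\log_2Q$ independent uniform subsets $R_1,\ldots,R_t$ of $\{1,\ldots,i-1\}$. Define, over $\mathbb F_2$,
\[
U(u,v)=[u\in S_i]\,[v\in T_i]\prod_{h=1}^t\Bigl(1+\sum_{g\in R_h}[u\in S_g]\,[v\in T_g]\Bigr).
\]
This is $1$ at every fresh pair. At any other pair of the rectangle it is $1$ with probability $2^{-t}=1/Q$. So if there are $f_i$ fresh pairs, $\E|U|\le f_i+n^2/Q$.

Expanding the product gives at most $Q^t=D$ terms, each a function of $u$ times a function of $v$. We thus obtain a factorization $U=XY$ in time $n^{1+o(1)}$. Apply Lemma~\ref{lem.product} and discard the listed pairs outside the rectangle. The expected time is $O(f_i+n^2/Q)$, and $\sum_if_i\le n^2$. The error probability is at most $Qn^{-3}$ in total.
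\end{proof}

\section{Basic Definitions}
\label{sec.def}

\begin{definition}[Nodes and arcs]
Each vertex $v$ has two \emph{nodes}, a tail $v^+$ and a head $v^-$. Each edge $uv$ gives two \emph{arcs}, $u^+v^-$ and $v^+u^-$. A node inherits the attributes of its vertex.
\end{definition}

We recall Edmonds' search \cite{Edm,LP} for a matching $M$. It maintains an alternating forest rooted at all the unmatched vertices. Each vertex is \emph{outer}, \emph{inner} or \emph{unreached}. The outer vertices are partitioned into \emph{blossoms} of odd size, possibly singletons, and
\begin{equation}\label{eq.forest}
\#\text{blossoms}-\#\text{inner vertices}=n-2|M|.
\end{equation}
These terms have Edmonds' meaning, not the one based on shortest alternating paths in \cite{Vaz}. Initially the unmatched vertices are singleton blossoms and all others are unreached.

\begin{definition}[Usable arc]
The arc $u^+v^-$ is \emph{usable} if $u$ is outer, and $v$ is neither inner nor in the blossom of $u$.
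\end{definition}

\emph{Processing} a usable arc grows a tree, or forms a larger blossom, or augments $M$ and ends the search. A search processes at most $n$ arcs. Edges may be supplied to it online, and it can continue until none of them gives a usable arc. This takes time $O(nL)$ plus constant time per supplied edge. A new blossom takes the name of its largest part, so each vertex is renamed $O(L)$ times in a search, and usability is tested in constant time.

\begin{definition}[Coloring]
Given a threshold $s\ge1$, a blossom is \emph{large} if it has more than $s$ vertices, and \emph{small} otherwise. The \emph{$s$-coloring} of the nodes is as follows.
\[
\begin{array}{l|cc}
\text{vertex }v&\text{color of }v^+&\text{color of }v^-\\\hline
\text{in a large blossom }B&B&B\\
\text{in a small blossom}&1&0\\
\text{inner}&0&1\\
\text{unreached}&0&0
\end{array}
\]
An arc is \emph{local} if its ends lie in the same small blossom. Usable arcs and local arcs are bichromatic. All other bichromatic arcs are \emph{passive}.
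\end{definition}

\begin{definition}[Hierarchy and level]
Let $J=6L$. A \emph{hierarchy} is a sequence $\Pi_0,\ldots,\Pi_J$ of partitions of the $2n$ nodes into \emph{clusters}, each partition refining the next. Initially each has a single cluster, and $\Pi_J$ always does. The \emph{level} of an arc is the least $j$ such that its ends share a cluster of $\Pi_j$.
\end{definition}

\begin{definition}[Minority nodes and refinement]
Given a coloring, the \emph{main color} of a cluster is its most frequent color, with ties broken by a fixed rule. The other nodes of the cluster are its \emph{minority nodes}. Let $D_j$ be the set of minority nodes of all clusters of $\Pi_j$. For $j<J$, REFINE$(j)$ replaces every cluster of $\Pi_0,\ldots,\Pi_j$ by its color classes.
\end{definition}

Three properties follow directly from the definitions.
\begin{description}
\item[(H1)] A bichromatic arc of level at most $j$ has an end in $D_j$.
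\item[(H2)] REFINE$(j)$ gives level $j+1$ to the bichromatic arcs of level at most $j$, and changes no other level.
\item[(H3)] For $i\le j$, REFINE$(j)$ at least halves the $\Pi_i$-cluster of each node of $D_i$. Clusters will never merge, so the cluster of a given node in a given partition is halved at most $2L$ times.
\end{description}

Each partition is kept in balanced trees with subtree sums: one over the nodes of each color class of a cluster, one over the classes of each cluster ordered by size, and one over the clusters. In time $O(L)$ we can then recolor or move a node, or sample a node of $D_j$ in proportion to fixed integer weights. We can enumerate $D_j$ in time $O(L)$ per node. A refinement moves only minority nodes, so by (H3) all refinements of a hierarchy take time $O(nL^3)$.

\section{The Algorithm}

The algorithm performs independent \emph{trials}. A trial first finds a nearly maximum matching by procedure START, and then completes it in a sequence of \emph{stages}. Both parts use procedure EXTRACT.

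\subsection{Procedure EXTRACT}

Let $A$ be a set of arcs, kept as a bit matrix, which never gains arcs. Given a forest and a set $C$ of nodes, EXTRACT$(C)$ removes from $A$, and returns, all its usable arcs with both ends in $C$. It is called at most $g=L^{41}$ times on a given set $A$.

Arrange the blossoms into at most $g+1$ groups. A blossom with at least $n/g$ vertices is a group by itself. The others are packed greedily into groups of at most $2n/g$ vertices, all but one of which have at least $n/g$. For each group $X$ submit the rectangle
\[
\{u\in X: u^+\in C\}\times\{v\notin X: v\text{ is not inner},\ v^-\in C\}
\]
to the procedure of Theorem~\ref{thm.fresh}, with $Q=L^{83}$, and remove the arcs of $A$ among the listed pairs. Then inspect all pairs inside each packed group directly, and remove the required arcs.

\subsection{Procedure START}

Let $A_2$ be the set of all arcs, and let $A_1$ and $A_0$ be empty lists. Perform $L^{40}$ rounds of the following, and return the largest matching found.
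\begin{enumerate}
\item Draw $\lceil n^{1.4}\rceil$ independent uniform pairs from $V\times V$, and as many arcs from $A_1$ if it is nonempty. Let $H$ consist of the edges of $G$ so drawn and the edges underlying $A_0$.
\item Find a maximum matching of $H$ by the MV algorithm. Run a search for this matching until $H$ has no usable arc.
\item Move the usable arcs of $A_1$ to $A_0$. Then move those of $A_2$ to $A_1$, by applying EXTRACT to the set of all nodes.
\end{enumerate}

\subsection{The Matrix, the Batches and the Buffer}

Let $\kappa_0$ be the least power of two that is at least $n/L^{40}$. There is one stage for each $\kappa=\kappa_0,\kappa_0/2,\ldots,1$, hence at most $L$ stages. Stage $\kappa$ aims to reduce the number of missing matched edges from at most $\kappa$ to at most $\kappa/2$. Its parameters are
\[
s_1=\frac n{L^{16}},\qquad\gamma_1=L^{-18},\qquad s_2=\frac n{\kappa L^4},\qquad\gamma_2=L^{-7},\qquad\mu=8ns_2JL.
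\]
Every arc of $G$ is in exactly one of the following places.
\begin{itemize}
\item The \emph{matrix} holds all arcs before the first stage, and never gains any. It has a single hierarchy for the whole trial, and uses the $s_1$-coloring.
\item A \emph{batch} is a set of arcs with its own hierarchy, and uses the $s_2$-coloring. When it is built, each node gets a list of its arcs in the batch. An arc that leaves the batch is marked, but stays in these lists.
\item The \emph{buffer} $F$ receives every arc removed from the matrix or from a batch. Its edges are supplied to the current search.
\end{itemize}
For an arc outside $F$, the words level, local and passive refer to the hierarchy and coloring of the place that holds it.

Batches have distinct nonnegative ranks. At the beginning of each search, if $|F|\ge\mu$, we \emph{flush} the buffer. That is, we take the least unused rank $r$ and build a batch of rank $r$, with a new hierarchy, from $F$ and the arcs remaining in the batches of smaller rank. Those batches are discarded and $F$ becomes empty.

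\subsection{Events}

Arcs are removed by random \emph{events}, each of which has a level and a \emph{rate}. A hierarchy has events of level $j$ only while its set $D_j$ is nonempty. If an event of level $J$ is drawn, the trial is abandoned; otherwise the event is carried out as follows. The forest does not change during an event, and $D_j$ and the main colors are taken at the beginning of the event.

\textbf{Events of a batch.} For each level $j$ there are two kinds.
\begin{itemize}
\item PROBE, of rate $2^{-j}$, one for each entry in the list of each node of $D_j$. If the arc is still in the batch and is usable, remove it. The probe is then \emph{successful}.
\item SPLIT$(j)$, of rate $\gamma_22^{-j}$. Read the lists of all nodes of $D_j$, remove the usable and local arcs of the batch found there, and execute REFINE$(j)$.
\end{itemize}

\textbf{Events of the matrix.} For each level $j$ there is one event, SCAN$(j)$, of rate $2^{-j}$. It treats each cluster $C$ of $\Pi_j$ that meets $D_j$. If $|C\cap D_j|\ge s_1$, it calls EXTRACT$(C)$. Otherwise it \emph{expels} the following nodes of $C$, all of which are minority nodes:
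\begin{itemize}
\item the outer tails, if the main color is $0$;
\item the heads that are not inner, if the main color is $1$;
\item the nodes of both these kinds outside $B$, if the main color is a large blossom $B$.
\end{itemize}
To expel $x$, remove from the matrix all arcs between $x$ and $C$, and make $x$ a singleton in $\Pi_0,\ldots,\Pi_j$. Finally, with probability $\gamma_1$, the scan removes the local arcs of the matrix at the nodes of $D_j$ and executes REFINE$(j)$.

\subsection{The Stages}

A scan must not remove too many arcs. This is ensured by procedure TEST. For each nonempty set $D_j$ of the matrix hierarchy, it draws $L^{36}$ independent uniform pairs from $D_j\times V$. A pair $(x,v)$ names the possible arc between $x$ and the node of $v$ of the opposite kind. If some pair names a usable arc of $G$, the search processes one such arc, which stays where it is held. Otherwise the test \emph{passes}.

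Procedure SETTLE processes usable arcs of $F$, and calls TEST as needed, until two conditions hold:
\begin{enumerate}
\item $F$ has no usable arc;
\item a test has passed since the last change to the forest or to the matrix hierarchy.
\end{enumerate}
Whenever an augmentation occurs, a new search begins and SETTLE continues with it.

Let $W$ be the least power of two that is at least $n^3$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Stage $\kappa$.} Move the arcs of all batches to $F$ and discard the batches. Begin a new search, call SETTLE, and set a clock to $0$. While the clock is below $W/\kappa$, perform the following \emph{step}.
\begin{enumerate}
\item Let $\Lambda$ be the least integer power of two that is at least $\kappa/W$ and at least the total rate of all events.
\item Draw at most one event, each with probability equal to its rate divided by $\Lambda$, and carry it out.
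\item Advance the clock by $1/\Lambda$ and call SETTLE.
\end{enumerate}
\end{minipage}}
\end{center}

The trial is also abandoned if stage $\kappa$ attempts more than $\kappa$ augmentations, or if the stages attempt more than $L^{41}$ calls to EXTRACT. Thus stage $\kappa$ has at most $\kappa+1$ searches, all stages together have at most $4\kappa_0$, and there are $O(L)$ batches at any time. The clock of stage $\kappa$ never exceeds $2W/\kappa$. Since $\Lambda\le n^{O(1)}$, the number of steps is bounded, so we may freely sum conditional expectations over the steps.

\section{The Arcs of a Maximum Matching}
\label{sec.structure}

Fix a maximum matching $M^*$, and let $A^*$ be the set of its arcs, so $|A^*|\le n$. The \emph{deficit} of the current matching is $k=|M^*|-|M|$. The next lemma shows that $A^*$ has many usable arcs, and not many more passive ones.

\begin{lemma}\label{lem.count}
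For any forest and threshold $s$, let $\alpha$ and $\beta$ be the numbers of usable and of passive arcs in $A^*$. Then
\[
\alpha\ge2k\qquad\text{and}\qquad\beta\le2\alpha+2n/s.
\]
\end{lemma}

\begin{proof}
Let there be $b$ blossoms and $i$ inner vertices. Let $a_B$ be the number of edges of $M^*$ leaving blossom $B$, and let $e=\sum_B\max(a_B-1,0)$. A blossom with $a_B=0$ has odd size, so it contains a vertex unmatched by $M^*$. Hence
\[
\sum_Ba_B\ge b-(n-2|M^*|)+e.
\]
Among the arcs of $A^*$ with an inner head, let $p$ have an outer tail and let $p'$ be the number of the others. Then $p+p'\le i$ and $\sum_Ba_B=\alpha+p$. With \eqref{eq.forest} this gives
\begin{equation}\label{eq.count}
\alpha\ge2k+e+p'.
\end{equation}

A passive arc with an outer tail has an inner head, and so its tail lies in a large blossom. A passive arc whose tail is not outer has a head that is inner or lies in a large blossom. So each passive arc of $A^*$ is counted by $p'$ or comes from an edge of $M^*$ leaving a large blossom. There are at most $n/s$ large blossoms, and therefore at most $n/s+e$ such edges. Thus $\beta\le p'+2e+2n/s$, and \eqref{eq.count} gives both claims.
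\end{proof}

\section{Proof of Correctness and Running Time}

\begin{lemma}\label{lem.extract}
All calls to EXTRACT on a set $A$ take total expected time $O(n^2)$. With probability at least $1-1/n$ they are all correct.
\end{lemma}

\begin{proof}
Every arc in a submitted rectangle is usable and has both ends in $C$. Suppose no fresh pair is missed. By induction, each rectangle is emptied of arcs of $A$: the earlier ones are empty, so every remaining arc in the current one is fresh. Any other required arc joins two blossoms of the same packed group, and is found directly.

At most $g(g+1)\le Q$ rectangles are submitted, so Theorem~\ref{thm.fresh} applies. Direct inspection covers at most $2n^2/g$ pairs in each of at most $g$ calls.
\end{proof}

Until the proof of Theorem~\ref{thm.main} we analyze an ideal trial, in which any error of EXTRACT is corrected at no cost.

\begin{lemma}\label{lem.start}
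START returns a matching of deficit at most $n/L^{40}$, in expected time $O(n^2)$.
\end{lemma}

\begin{proof}
After step 2 of a round, no arc of $A_0$ is usable. If the deficit exceeds $n/L^{40}$, then by Lemma~\ref{lem.count} more than $2n/L^{40}$ arcs of $A^*$ move in step 3. Each arc moves at most twice, so this cannot happen in all $L^{40}$ rounds.

Usability is determined by labeling each vertex as inner, as unreached, or with the name of its blossom. There are at most $(n+2)^n\le e^{2nL}$ labelings. Fix one, and consider one of the two populations sampled in step 1. If more than a fraction $4Ln^{-0.4}$ of it consists of usable arcs, the sample misses all of them with probability at most $e^{-4nL}$.

The labeling found in step 2 makes no sampled arc usable. So, except with exponentially small probability, every round adds at most $4Ln^{1.6}$ arcs to $A_1$ and at most $4Ln^{-0.4}|A_1|\le n^{1.2}L^{O(1)}$ arcs to $A_0$. Then $H$ always has $O(n^{1.4})$ edges, and by the MV bound \cite{MV,Vaz} a round takes time $O(n^{1.9})$ apart from EXTRACT. The exceptional case takes polynomial time and is negligible. Lemma~\ref{lem.extract} completes the proof.
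\end{proof}

\begin{lemma}\label{lem.events}
At the beginning of a step, let $a$ be an arc of level $i$ in the matrix or in a batch.
\begin{enumerate}
\item If $a$ is usable, some event of rate $2^{-i}$ removes it or abandons the trial.
\item If an event of level $j$ changes the level of $a$ without removing it, then $a$ is passive, the event executes REFINE$(j)$ on its hierarchy, and its new level is $j+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
SCAN$(j)$ removes every usable arc of the matrix of level at most $j$. Indeed, such an arc lies in a cluster $C$ of $\Pi_j$ that meets $D_j$. If EXTRACT$(C)$ is not called, one of its ends is expelled: its tail if the main color is $0$, its head if the main color is $1$, and an end outside $B$ if the main color is $B$. This proves the first claim for the matrix. For a batch, (H1) provides a probe of level $i$ for $a$.

Expelling a node does not change the level of any arc that remains. Before REFINE$(j)$ is executed, all usable and local arcs of level at most $j$ have been removed, by (H1) and the preceding paragraph. The second claim now follows from (H2).
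\end{proof}

\begin{lemma}\label{lem.success}
With probability $1-O(1/L)$, the trial is not abandoned and ends with a maximum matching.
\end{lemma}

\begin{proof}
Give an arc weight $0$ if it is in $F$, and weight $2^i$ if it is elsewhere and has level $i$. If the trial is abandoned, all weights become $0$. Let $\Phi$ be the total weight of $A^*$. Initially $\Phi\le n$. Outside events, $\Phi$ rises only at a flush, and then by at most $n$. These contributions total $O(n^2)$.

Consider a step of stage $\kappa$. Let $\alpha$ be the number of usable arcs of $A^*$, and let $\beta_1,\beta_2$ be the numbers of its passive arcs for the thresholds $s_1,s_2$. After SETTLE no usable arc is in $F$. By Lemma~\ref{lem.events}, each usable arc of $A^*$ therefore loses weight at least $2^i\cdot2^{-i}/\Lambda=1/\Lambda$ in expectation.

Only passive arcs gain weight. A passive arc of the matrix gains in expectation at most $\sum_{j<J}2^{j+1}\gamma_12^{-j}/\Lambda=2J\gamma_1/\Lambda$. The same holds in a batch, with $\gamma_2$. By Lemma~\ref{lem.count}, the change $\Delta\Phi$ caused by the event satisfies
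\begin{align*}
\Lambda\,\E[\Delta\Phi\mid\text{past}]
&\le-\alpha+2J(\gamma_1\beta_1+\gamma_2\beta_2)\\
&\le-\alpha+4J(\gamma_1+\gamma_2)\alpha+4J\Bigl(\frac{\gamma_1n}{s_1}+\frac{\gamma_2n}{s_2}\Bigr)
\le-\frac\alpha2+\frac{24}L+\frac{24\kappa}{L^2}.
\end{align*}
The sum of $1/\Lambda$ over stage $\kappa$ is at most $2W/\kappa$. Since $\Phi\ge0$,
\begin{equation}\label{eq.drift}
\E\sum_{\text{steps}}\frac\alpha{2\Lambda}\le O(n^2)+\sum_\kappa\frac{2W}\kappa\Bigl(\frac{24}L+\frac{24\kappa}{L^2}\Bigr)=O(W/L).
\end{equation}

Suppose some stage $\kappa$ runs to its end with deficit above $\kappa/2$. The deficit never increases, so Lemma~\ref{lem.count} gives $\alpha>\kappa$ at each of its steps. Then $\sum\alpha/\Lambda>W$. By \eqref{eq.drift} and Markov's inequality, this has probability $O(1/L)$. If it does not happen, then by Lemma~\ref{lem.start} each stage $\kappa$ starts with deficit at most $\kappa$. So the limit on augmentations is respected, and if the last stage is completed the deficit is $0$.

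Two causes of abandonment remain. The events of level $J$ have total rate $O(n^2L2^{-J})$, and the clocks of all stages total at most $4W$. So such an event is drawn with probability $O(L/n)$.

For the last cause, let $Z$ be the sum of $|D_j|$ over all scans carried out. With probability $\gamma_1$ a scan ends with a refinement, and then the $\Pi_j$-cluster of every node of $D_j$, expelled or not, has been halved. By (H3), $|D_j|$ sums to at most $4nJL$ over these scans. Hence
\begin{equation}\label{eq.Z}
\E Z\le4nJL/\gamma_1=O(nL^{20}).
\end{equation}
The scans call EXTRACT at most $Z/s_1$ times, which is $O(L^{36})$ in expectation. So the limit $L^{41}$ is exceeded with probability $O(L^{-5})$.
\end{proof}

\begin{lemma}\label{lem.matrix}
The scans and tests take total expected time $O(n^2)$. The number $R$ of arcs that ever leave the matrix satisfies $\E R=O(n^2/L^{14})$.
\end{lemma}

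\begin{proof}
\textbf{Tests.} The forest changes $O(n\kappa_0)$ times. The matrix hierarchy changes at most $2nJ$ times, since each change creates a cluster. So there are $O(n^2/L^{40})$ tests, each taking time $O(L^{38})$.

If more than $L^{-34}n|D_j|$ usable arcs have an end in $D_j$, a test passes with probability at most $e^{-L^2}$. Each scan takes place in a state for which a test has passed. So, except with probability at most $n^2e^{-L^2}$, at most $L^{-34}n|D_j|$ usable arcs have an end in $D_j$ whenever SCAN$(j)$ is carried out.

\textbf{Removed arcs.} Every usable arc removed by a scan has an end in $D_j$. By \eqref{eq.Z}, the expected number of these arcs is $O(n^2/L^{14})$.

Suppose $x$ is expelled from $C$. In each of the three cases, every arc between $x$ and a node of the main color is usable or local. There are at most $s_1$ local arcs at $x$, and $C$ has fewer than $s_1$ minority nodes. So the expulsion removes at most $2s_1$ arcs that are not usable. A singleton is never a minority node, so each node is expelled at most once per level. Thus there are at most $2nJ$ expulsions, and they remove $O(n^2/L^{15})$ such arcs.

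The scans that end with a refinement remove at most $4nJLs_1=O(n^2/L^{14})$ further local arcs. They are found within the same time bound, by going through the small blossom, if any, of each node of $D_j$. This proves the bound on $\E R$.

\textbf{Time for the scans.} Keep the matrix packed into words, both by rows and by columns, and keep a packed bit vector for each cluster of its hierarchy. In a refinement the main color class keeps the old vector. At most $2n$ clusters per level are ever created, each in time $O(n/L)$, for a total of $O(n^2)$.

An expulsion intersects a row or column with the vector of $C$ and lists the result by table lookup. With the updates to the partitions, this takes time $O(n/L)$ plus constant time per removed arc. So the at most $2nJ$ expulsions take time $O(n^2)$. Enumerating the sets $D_j$ takes time $O(ZL)$, the refinements take $O(nL^3)$, and Lemma~\ref{lem.extract} covers EXTRACT.
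\end{proof}

\begin{lemma}\label{lem.batches}
All other work in the stages takes expected time $O(n^2/L)$.
\end{lemma}

\begin{proof}
Fix a stage $\kappa$. Let $I$ be the total size of the buffer over its flushes, so that it builds at most $I/\mu$ batches. We first bound $I$ by counting the arcs that enter $F$, with multiplicity.

\begin{itemize}
\item The arcs in $F$ when the first search of the stage begins, together with those leaving the matrix during the stage, number at most $R$.
\item By (H3), the splits of one batch read the list of each node at most $2JL$ times, and each reading removes at most $s_2$ local arcs. So a batch loses at most $4ns_2JL=\mu/2$ local arcs, and all batches lose at most $I/2$.
\item Let $Y$ be the number of usable arcs removed from batches. After a successful probe the search processes an arc, so there are $O(n\kappa)$ successful probes. Suppose that at some step $u$ usable arcs of a batch have an end in its set $D_j$, where $j<J$. A successful probe of level $j$ in this batch has probability at least $u2^{-j}/\Lambda$, while SPLIT$(j)$ removes $u\gamma_22^{-j}/\Lambda$ usable arcs in expectation. Summing over steps, batches and levels gives $\E Y=O(n\kappa)$.
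\end{itemize}
Thus $I\le R+I/2+Y$. By Lemma~\ref{lem.matrix}, $\E I=O(n^2/L^{14})$, and the same bound holds for the expected number of arcs entering $F$.

\textbf{Batches.} A flushed arc takes part in the building of $O(L)$ batches before it returns to $F$, since its rank increases each time. The lists of all batches therefore have total length $O(IL)$, and the splits read $O(IL^3)$ entries. As $\mu\ge n$, building and refining the hierarchies takes time $O(IL^3)$, which also bounds the number of splits.

At any step, for any batch and level $j<J$, the probability of a probe is $1/\gamma_2$ times the expected number of entries read by the corresponding split. So the expected number of probes is $O(L^{10}\,\E I)=O(n^2/L^4)$.

\textbf{Steps.} By \eqref{eq.Z} the expected number of scans is $O(nL^{20})$. A step with $\Lambda=\kappa/W$ ends the stage, and any other step draws an event with probability above $1/2$. So the stage has $O(n^2/L^4)$ steps in expectation.

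There are $O(L^2)$ partitions, and their trees give the total length of the lists of each $D_j$. Rates and clock values are dyadic numbers of $O(L)$ bits. Hence an event is drawn in expected time $O(L^2)$, and the steps cost $O(n^2/L^2)$.

\textbf{Searches.} After its flush, if any, a search starts with $|F|<\mu=O(n^2/(\kappa L^2))$. It takes time $O(\mu+nL)$, plus constant time for each arc entering $F$. It also causes $O(nL)$ recolorings, each costing $O(L^3)$ over all partitions. The at most $\kappa+1$ searches therefore take expected time $O(n^2/L^2)$.

Each stage thus costs $O(n^2/L^2)$, and there are at most $L$ stages.
\end{proof}

\begin{theorem}\label{thm.main}
There is a randomized algorithm which, given a simple graph on $n$ vertices, always outputs a maximum matching and runs in expected time $O(n^2)$ on a word RAM with words of $\Theta(\log n)$ bits.
\end{theorem}

\begin{proof}
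The adjacency matrix and its packed copies are built in time $O(n^2)$. By Lemmas~\ref{lem.start}, \ref{lem.matrix} and \ref{lem.batches}, an ideal trial has expected time at most $Cn^2$, for a constant $C$. By Lemma~\ref{lem.success} it ends with a maximum matching with probability $1-o(1)$. The actual trial uses EXTRACT on two sets, so by Lemma~\ref{lem.extract} it coincides with the ideal one except with probability at most $2/n$.

Abandon a trial if it runs for more than $4Cn^2$ operations. By Markov's inequality it still produces a maximum matching with probability at least $1/2$. Check its output by one search to which all of $E$ is supplied, in time $O(n^2)$. If the search augments, the matching was not maximum. Otherwise no usable arc remains, and Lemma~\ref{lem.count} gives $k=0$. Repeat until a matching passes the check. The expected number of trials is at most two.
\end{proof}

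\section{Discussion}

The forest of the final check gives the Gallai--Edmonds decomposition \cite{LP}. So this decomposition, and a minimum vertex cover if the graph is bipartite, are also obtained in expected time $O(n^2)$.

The statement one would most like is time $O(m+n)$ at every density. We have proved it only for $m=\Omega(n^2)$. The main obstacle for our method is Section~\ref{sec.fresh}, which pays for each fresh pair whether or not it is an edge. We do not know how to answer polylogarithmically many adaptive rectangle requests on a sparse graph in total time $O(m)$. We also leave open whether the bound $O(n^2)$ can be achieved deterministically, or without word operations.

\end{document}
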